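# The sharp $L^p$ loss for wave equations with rough coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the wave group of a uniformly elliptic operator with $C^{1,1}$ coefficients on $\mathbb R^n$ loses at most $(n-1)|1/p-1/2|$ derivatives on $L^p$, for all $n\ge2$ and $1<p<\infty$. Derivatives are measured by powers of the operator. Up to the endpoint, the same holds when the gradient of the coefficients has modulus of continuity $o(\tau\log^2(1/\tau))$. This threshold is sharp: just beyond it, the loss can jump to the largest possible value, $n|1/p-1/2|$.

## 1. Introduction

Let $n\ge 2$ and
$$L=-\varrho^{-1}\sum_{i,j}\partial_i(\varrho\,a^{ij}\partial_j).$$
Here $a=(a^{ij})$ is real, symmetric, bounded and uniformly positive definite, and $\varrho$ lies between two positive constants. The operator $L$ is self-adjoint on $L^2(\mathbb R^n,\varrho\,dx)$. This class includes divergence form operators and Laplace–Beltrami operators. For $1<p<\infty$, we ask for which $s\ge0$
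$$(1+L)^{-s/2}e^{it\sqrt L}\ \text{ is bounded on }L^p(\mathbb R^n).\tag{1.1}$$
Put $s_p=(n-1)|1/p-1/2|$.

### Previous results

- For $L=-\Delta$ and $t\neq0$, (1.1) holds exactly when $s\ge s_p$ (Peral [P], Miyachi [M]). Seeger, Sogge and Stein [SSS] extended this to smooth coefficients.
- For measurable coefficients, spectral multiplier theory gives (1.1) for $s>n|1/p-1/2|$ [DOS].
- Hassell and Rozendaal [HR] obtained the loss $s_p$ for $C^{1,1}$ coefficients **provided $s_p<1$**. This covers all $p$ only if $n\le3$. For $C^r$ coefficients with $r>2$, they need $s_p<r-1$. The same restriction appears in the recent work of Rozendaal and Schippa [RS, §1.2].
- Frey and Portal [FP] obtained the loss $s_p$ for Lipschitz coefficients with separated variables.

Strichartz estimates can fail below $C^{1,1}$ [SS, SmT]. To my knowledge, no counterexample to the fixed-time estimate was known.

### New results

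**Theorem 1.** *Let $n\ge2$.*

*(a) If $a,\varrho\in W^{2,\infty}$, then (1.1) holds for all $1<p<\infty$ and $s\ge s_p$, locally uniformly in $t$.*

*(b) Suppose that $\nabla a$ and $\nabla\varrho$ are bounded and have modulus of continuity $o(\tau\log^2(1/\tau))$. Then (1.1) holds for all $1<p<\infty$ and $s>s_p$, locally uniformly in $t$.*

*(c) Let $\Omega:(0,\frac12]\to[1,\infty)$ satisfy $\Omega(\tau)\to\infty$ as $\tau\to0$. There is a $C^1$ Riemannian metric $g$ on $\mathbb R^n$, Euclidean outside a compact set, with*
$$|\nabla g(x)-\nabla g(x')|\le\tau\log^2(1/\tau)\,\Omega(\tau),\qquad 0<\tau=|x-x'|\le\tfrac12,\tag{1.2}$$
*and with the following property. For $L=-\Delta_g$, $t=1$ and every $1<p<\infty$, (1.1) holds if and only if $s\ge n|1/p-1/2|$.*

Part (b) covers the Zygmund class $C^2_*$. The metric in (c) belongs to $C^r$ for every $r<2$. So the optimal loss over $C^r$ coefficients is $(n-1)|1/p-1/2|$ for $r\ge2$, and $n|1/p-1/2|$ for $r<2$.

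In classical Sobolev spaces we obtain the following.

**Corollary.** *Let $\varrho=1$ and $a\in W^{2,\infty}$. Then $e^{it\sqrt L}:W^{s+s_p,p}\to W^{s,p}$ is bounded whenever $-3\le s\le3-s_p$. In particular, for $n\le7$ it maps $W^{s_p,p}$ to $L^p$ for all $1<p<\infty$.*

The positive results come from the following inequality.

**Theorem 2.** *Let $a,\varrho\in W^{2,\infty}$. If $f$ is supported in a ball of radius $r\le1$, then*
$$\|\cos(t\sqrt L)f\|_1\le Ce^{C|t|}r^{1/2}\|f\|_2 .$$
*The constant depends only on $n$, the ellipticity bounds and the $W^{2,\infty}$ norms.*

### Method

Both halves of the proof have parallels in the work of Sugimoto and Tomita [ST] on modulation spaces.

They cut a symbol into frequency boxes whose side is the symbol's own oscillation frequency. The only loss is then the cost of changing from that scale to the scale of the norm. We prove a similar estimate for each dyadic piece of the coefficients, in a weighted $L^2$ norm on phase space (Lemma 2.1). There the exponent of the cost does not depend on $n$, which is what removes the restriction $s_p<1$. We do not extend the stronger invariance of the spaces $\mathcal H^p_{FIO}$ proved in [HR].

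The counterexample in [ST] is a lattice of bumps, each carrying its own modulation: $\sum_\nu e^{-i\nu\cdot(x-\nu)}\Phi(x-\nu)$. We realize it as an array of prisms, and place about $\log\lambda$ such arrays along a negatively curved tube. They split one wave front of frequency $\lambda$ into nearly $\lambda$ essentially disjoint fronts.

The wave packets and the quasi-distance below come from [SSS, S1, GT]. Weighted phase space norms were used in [S2] to propagate singularities. Section 4 also uses logarithmic-time propagation in negative curvature, as in [B], and Córdoba's $L^2$ argument [C].

## 2. Proof of Theorem 2

Fix $\gamma=3/4$; only $\frac12<\gamma<1$ matters. In Sections 2 and 3, $\lambda\ge1$ is dyadic and $N$ is arbitrarily large. We write $\hat\xi=\xi/|\xi|$, and $H^s$ is the $L^2$ Sobolev space.

### 2.1 Phase space

On $Z=\mathbb R^n\times S^{n-1}$, with points $z=(y,\omega)$, put
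$$\delta(z,z')=|\omega\cdot(y-y')|+|y-y'|^2+|\omega-\omega'|^2 .$$
Up to constant factors, $\delta$ is symmetric and satisfies the triangle inequality. A ball of radius $\rho$ has measure $\approx\min(\rho^n,\rho^{n/2})$, so $Z$ is doubling.

Let $h(x,\xi)=(a(x)\xi\cdot\xi)^{1/2}$. Its Hamilton flow projects to the flow $\Phi_t$ on $Z$ of the Lipschitz vector field
$$V=h_\xi(y,\omega)\cdot\nabla_y-h_x(y,\omega)\cdot\nabla_\omega ,$$
where $\nabla_\omega$ is the spherical gradient. For $|t|\le1$ the maps $\Phi_t$ are uniformly bi-Lipschitz. As in [S1],
$$\delta(\Phi_tz,\Phi_tz')\le Ce^{C|t|}\delta(z,z').\tag{2.1}$$

It suffices to check this for $|t|\le1$. The Hamilton trajectories starting at $z,z'$ satisfy $|\xi|\approx|\xi'|\approx1$ and $|y-y'|^2+|\xi-\xi'|^2\lesssim\delta(z,z')$. By Euler's identity,
$$\tfrac d{dt}\,\xi\cdot(y-y')=\big[h(y,\xi)-h(y',\xi)-h_x(y,\xi)\cdot(y-y')\big]+\big[h(y',\xi)-h_\xi(y',\xi')\cdot\xi\big].$$
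Both brackets are second order Taylor remainders, so they are $O(\delta(z,z'))$. This proves (2.1).

### 2.2 Wave packets

We write $\sigma\in\mathcal M_\lambda$ if
$$\sigma(\omega,\xi)=\lambda^{(n-1)/4}F\big(\omega,|\xi|/\lambda,\lambda^{1/2}(\hat\xi-\omega)\big),$$
where $F(\omega,\cdot,\cdot)$ is supported in $[\frac12,2]\times\{|\eta|\le\frac12\}$ and is bounded in $C^\infty$ uniformly in $\omega$ and $\lambda$.

Put $W_\sigma v(y,\omega)=\sigma(\omega,D)v(y)$. By Plancherel's theorem, $W_\sigma:L^2(\mathbb R^n)\to L^2(Z)$ is uniformly bounded. The operators $\lambda^{1/2}\partial_\xi$ and $\lambda\,\omega\cdot\partial_\xi$ preserve $\mathcal M_\lambda$. Hence the convolution kernel of $\sigma(\omega,D)$ satisfies
$$|k_\sigma(\omega,y-x)|\lesssim\lambda^{(3n+1)/4}\big(1+\lambda\,\delta(z,(x,\omega))\big)^{-N}.\tag{2.2}$$
In particular, $\|k_\sigma(\omega,\cdot)\|_1\lesssim\lambda^{(n-1)/4}$.

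Choose a real smooth $\beta$ supported in $[\frac12,2]$ with $\sum_\lambda\beta(s/\lambda)^2\le1$, with equality for $s\ge1$. Choose a real $\chi\in C_c^\infty(-\frac14,\frac14)$ with $\chi(0)=1$. Put
$$\phi_\lambda(\omega,\xi)=\kappa_\lambda\,\beta(|\xi|/\lambda)\,\chi(\lambda|\hat\xi-\omega|^2),\qquad W_\lambda=W_{\phi_\lambda},$$
where $\kappa_\lambda\approx\lambda^{(n-1)/4}$ is chosen so that $W_\lambda^*W_\lambda=\beta(|D|/\lambda)^2$.

For a nonempty set $\Lambda\subset Z$, define
$$d_\Lambda(z)=\min\Big(1,\inf_{z'\in\Lambda}\delta(z,z')\Big),\qquad w_\lambda=(\lambda^{-1}+d_\Lambda)^\gamma,$$
$$\|v\|_\Lambda=\|v\|_{H^{-\gamma}}+\Big(\sum_\lambda\|w_\lambda W_\lambda v\|_2^2\Big)^{1/2}.$$
Then $\|v\|_\Lambda\lesssim\|v\|_2$, and
$$w_\lambda(z)\lesssim(1+\lambda\delta(z,z'))^\gamma\,w_\lambda(z').\tag{2.3}$$
All constants are independent of $\Lambda$.

**Lemma 2.1 (cost of changing scale).** *Let $\sigma\in\mathcal M_\lambda$ and $\sigma'\in\mathcal M_{\lambda'}$, with $\lambda/8\le\lambda'\le8\lambda$. Let $b\in L^\infty$ have Fourier support in $\{|\eta|\le\mu\}$, where $\lambda^{1/2}\le\mu\le\lambda$. Then*
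$$\|w_\lambda W_\sigma\,b\,W_{\sigma'}^*F\|_2\lesssim(\mu^2/\lambda)^\gamma\|b\|_\infty\|w_\lambda F\|_2 .$$
*If $\mu=\lambda^{1/2}$, then $b=b_y(x)$ may also depend on the output variable $y$.*

*Proof.* Let $\|b\|_\infty=1$. The operator is uniformly bounded on $L^2(Z)$. Its kernel is
$$K(z,z')=\int k_\sigma(\omega,y-x)\,b(x)\,\overline{k_{\sigma'}(\omega',y'-x)}\,dx .$$
By the Fourier supports, $K=0$ unless $|\omega-\omega'|\lesssim\mu/\lambda$. Let $\rho=C_1\mu^2/\lambda^2$ with $C_1$ large. For every $x$,
$$\delta(z,z')\lesssim\delta(z,(x,\omega))+|\omega-\omega'|^2+\delta(z',(x,\omega')).$$
Thus (2.2) gives $|K|\lesssim\lambda^n(1+\lambda\delta)^{-N}$ where $\delta\ge\rho$. By Schur's test and (2.3), the kernel $K1_{\delta\ge\rho}$ defines a bounded operator both with and without the weight.

By subtraction, $K1_{\delta<\rho}$ is bounded on unweighted $L^2(Z)$. Cover $Z$ by balls of radius $\rho$ whose fixed dilates have bounded overlap. The output on each ball depends only on the input on its dilate. On that dilate, $w_\lambda$ varies by a factor $\lesssim(\lambda\rho)^\gamma$. Summing squares proves the estimate.

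If $\mu=\lambda^{1/2}$, then $|K|\lesssim\lambda^n(1+\lambda\delta)^{-N}$ everywhere, and this remains true when $b$ depends on $y$. Schur's test alone then suffices. ∎

### 2.3 An approximate square root

The symbol of $L$ is $h^2+l$, where $l=-i\varrho^{-1}\sum\partial_i(\varrho a^{ij})\xi_j$. Put
$$h_0=\frac{l+i\,h_\xi\cdot h_x}{2h},\qquad P=(h+h_0)(x,D).$$
Whenever we quantize a homogeneous symbol, we first cut it off smoothly near $\xi=0$, leaving it unchanged for $|\xi|\ge\frac12$.

Expanding in spherical harmonics writes $h$ and $h_0$ as sums of terms
$$c(x)m(\xi),\qquad c\in W^{j,\infty},\quad m\text{ homogeneous of degree }j-1.\tag{2.4}$$
Here $j=2$ for $h$ and $j=1$ for $h_0$. The norms of the $c$'s decay rapidly, and each seminorm of the $m$'s grows polynomially. We may therefore estimate term by term. In particular, $P:H^{s+1}\to H^s$ is bounded for $-1\le s\le0$.

**Lemma 2.2.** $\|(P^2-L)u\|_2\lesssim\|u\|_{H^{1-\gamma}}$.

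*Proof.* For $c,m$ as in (2.4), let
$$R=m(D)c-\sum_{|\alpha|<j}(D^\alpha c)(\partial^\alpha m)(D).$$
We claim that $R:H^{-\gamma}\to L^2$ is bounded.

Let $R_\lambda$ correspond to the dyadic piece $m_\lambda$ of $m$. By Taylor's formula its kernel is $O(\lambda^{n+j-1}|x-y|^j(1+\lambda|x-y|)^{-N})$, so $\|R_\lambda\|_{2\to2}\lesssim\lambda^{-1}$. The frequencies $\lesssim\lambda$ of a function $v$ therefore contribute $O(\lambda^{\gamma-1}\|v\|_{H^{-\gamma}})$.

For a dyadic piece $v_\mu$ with $\mu\gg\lambda$, we have $R_\lambda v_\mu=m_\lambda(D)(cv_\mu)$. Only frequencies $\gtrsim\mu$ of $c$ matter here, so
$$\|R_\lambda v_\mu\|_2\lesssim\lambda^{j-1}\mu^{\gamma-j}\|v\|_{H^{-\gamma}}.$$
Summing in $\mu$ and $\lambda$ proves the claim.

We also use the Calderón–Coifman–Meyer theorem [CM]: $[m(D),c]$ is bounded on $L^2$ if $m\in S^1_{1,0}$ and $c$ is Lipschitz. Together, these facts show that, modulo a bounded operator $H^{1-\gamma}\to L^2$, the operator $P^2$ has symbol
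$$h^2-ih_\xi\cdot h_x+2hh_0=h^2+l.\qquad∎$$

**Lemma 2.3.** *The operators $E_\lambda=iW_\lambda P-VW_\lambda$ satisfy*
$$\sum_\lambda\|w_\lambda E_\lambda v\|_2^2\lesssim\|v\|_\Lambda^2.$$

*Proof.* It suffices to bound $\|w_\lambda E_\lambda v\|_2$ by a constant times
$$A_\lambda=\lambda^{\gamma-1}\|v\|_{H^{-\gamma}}+\sum_{\lambda/8\le\lambda'\le8\lambda}\|w_{\lambda'}W_{\lambda'}v\|_2 .$$
Since $V$ is linear in $h$, we treat one term (2.4). For $\lambda<16$ the bound is immediate, because multiplication by $c$ is bounded on $H^{1-j-\gamma}$.

Let $\lambda\ge16$. Use smooth frequency cutoffs to write $c=\tilde c+\sum_\mu c_\mu$, where $\mu=2^k\lambda^{1/2}$ with $k\ge1$. Here $\tilde c$ has frequencies at most $\lambda^{1/2}$, while $c_\mu$ has frequencies at most $\mu$ and $\|c_\mu\|_\infty\lesssim\mu^{-j}$.

*Terms with $\mu>\lambda/4$.* Only frequencies $\lesssim\mu$ of $v$ contribute. Hence
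$$\|W_\lambda c_\mu m(D)v\|_2\lesssim\mu^{\gamma-1}\|v\|_{H^{-\gamma}},$$
and the sum over $\mu$ is $O(A_\lambda)$.

*Terms with $\mu\le\lambda/4$.* We may replace $v$ by $\sum_{\lambda/8\le\lambda'\le8\lambda}W_{\lambda'}^*W_{\lambda'}v$. Since $\bar m\phi_{\lambda'}\in\lambda^{j-1}\mathcal M_{\lambda'}$, Lemma 2.1 bounds the total by
$$\sum_\mu\lambda^{j-1}\mu^{-j}(\mu^2/\lambda)^\gamma A_\lambda\le\sum_\mu(\mu^2/\lambda)^{\gamma-1}A_\lambda\lesssim A_\lambda .$$
When $j=1$, Lemma 2.1 also handles $\tilde c$.

*The term $\tilde c$ when $j=2$.* Write
$$\tilde c(x)=\tilde c(y)+\nabla\tilde c(y)\cdot(x-y)+\sum_{|\alpha|=2}(x-y)^\alpha b_{\alpha,y}(x).$$
By the integral form of the remainder, $b_{\alpha,y}$ is bounded and has frequencies at most $\lambda^{1/2}$. The factor $(x-y)^\alpha$ replaces $\phi=\phi_\lambda$ by $-\partial_\xi^\alpha\phi\in\lambda^{-1}\mathcal M_\lambda$. The last assertion of Lemma 2.1 therefore bounds the remainder by $CA_\lambda$.

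The first two terms contribute to $iW_\lambda\tilde c\,m(D)$ the symbol
$$i\tilde c(y)\,m\phi+m\,\nabla\tilde c(y)\cdot\partial_\xi\phi .$$
Lemma 2.1 with $b=1$ gives $\|w_\lambda W_\sigma v\|_2\lesssim A_\lambda$ for all $\sigma\in\mathcal M_\lambda$. Since $c-\tilde c=O(\lambda^{-1})$ and $\nabla(c-\tilde c)=O(\lambda^{-1/2})$, we may replace $\tilde c$ by $c$. After subtracting the corresponding part of $VW_\lambda$, we are left with
$$ic(y)\big(m(\xi)-\nabla m(\omega)\cdot\xi\big)\phi+\nabla c(y)\cdot\big(m(\xi)\partial_\xi\phi+m(\omega)\nabla_\omega\phi\big).$$

By Euler's identity, $m(\hat\xi)-\nabla m(\omega)\cdot\hat\xi$ vanishes to second order at $\hat\xi=\omega$. So the factor multiplying $c(y)$ lies in $\mathcal M_\lambda$.

The factor multiplying $\nabla c(y)$ also lies in $\mathcal M_\lambda$. Indeed, $(m(\hat\xi)-m(\omega))|\xi|\partial_\xi\phi\in\mathcal M_\lambda$, and direct differentiation gives
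$$|\xi|\partial_\xi\phi+\nabla_\omega\phi=\kappa_\lambda\Big(\frac{\xi}{\lambda}\,\beta'\chi-\lambda|\hat\xi-\omega|^2(\hat\xi+\omega)\,\beta\chi'\Big)\in\mathcal M_\lambda.\qquad∎$$

### 2.4 End of the proof

Assume $t\ge0$, $\|f\|_2=1$ and $\operatorname{supp}f\subset B(0,r)$. By Sobolev embedding and Hölder's inequality, $\|f\|_{H^{-\gamma}}\lesssim r^\gamma$.

Put $u=L^{-1/2}\sin(t\sqrt L)f$ and $v^\pm=u_t\mp iPu$. Then
$$\cos(t\sqrt L)f=\tfrac12(v^++v^-),\qquad v^\pm(0)=f,\qquad(\partial_t\pm iP)v^\pm=G:=(P^2-L)u .$$
For $|s|\le1$ we have $\|(1+L)^{s/2}\cdot\|_2\approx\|\cdot\|_{H^s}$. The spectral theorem and Lemma 2.2 give
$$r^\gamma\|v^\pm(t)\|_2+\|v^\pm(t)\|_{H^{-\gamma}}+\|G(t)\|_2\lesssim(1+t)r^\gamma.\tag{2.5}$$
We treat $v=v^+$; for $v^-$, reverse the flow. Let $\Lambda_t=\Phi_t(\{0\}\times S^{n-1})$.

**Step 1: $\|f\|_{\Lambda_0}\lesssim r^\gamma$.** We have $d_{\Lambda_0}\le\delta_0:=|\omega\cdot y|+|y|^2$. The regions $\delta_0\le6(r+\lambda^{-1})$ contribute $O(r^\gamma+\|f\|_{H^{-\gamma}})$ in total.

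Outside these regions, (2.2) gives $|W_\lambda f|\lesssim r^{n/2}\lambda^{(3n+1)/4}(\lambda\delta_0)^{-N}$. Also $|\{\delta_0\le\rho\}|\lesssim\rho^{(n+1)/2}$. The contribution to the squared norm is therefore
$$\lesssim r^{2\gamma}\sum_\lambda(\lambda r)^{n-2\gamma}(1+\lambda r)^{-N}\lesssim r^{2\gamma}.$$

**Step 2: propagation.** We have $(\partial_t+V)W_\lambda v=W_\lambda G-E_\lambda v$. By (2.1), $d_{\Lambda_t}\circ\Phi_{t-s}\lesssim d_{\Lambda_s}$ for $|t-s|\le1$. Integrate along the flow and apply Lemma 2.3 and (2.5). For $0\le t-t_0\le1$ this gives
$$\|v(t)\|_{\Lambda_t}\lesssim\|v(t_0)\|_{\Lambda_{t_0}}+(1+t)r^\gamma+\int_{t_0}^t\|v(s)\|_{\Lambda_s}\,ds .$$
Gronwall's inequality and iteration yield
$$\|v(t)\|_{\Lambda_t}\lesssim e^{Ct}r^\gamma.\tag{2.6}$$

**Step 3: the $L^1$ bound.** Let $\rho\le1$. Suppose that the functions $F_\lambda$, $\lambda\ge1/\rho$, are all supported in one ball of radius $C\rho$ about $(y_0,\omega_0)$. We claim that
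$$\Big\|\sum_\lambda W_\lambda^*F_\lambda\Big\|_1\lesssim\rho^{(n+1)/4}\Big(\sum_\lambda\|F_\lambda\|_2^2\Big)^{1/2}.\tag{2.7}$$
For large $C'$, consider the plate $\{x:\delta((x,\omega_0),(y_0,\omega_0))\le C'\rho\}$. It has measure $\lesssim\rho^{(n+1)/2}$, so on it the claim follows from Cauchy–Schwarz. Off the plate, (2.2) bounds the $L^1$ norm of each term by a constant times
$$\lambda^{(n-1)/4}(\lambda\rho)^{-N}\|F_\lambda\|_1\lesssim\rho^{(n+1)/4}(\lambda\rho)^{(n-1)/4-N}\|F_\lambda\|_2 .$$
This is summable, which proves (2.7).

Now for dyadic $\rho\in[r,4]$, let $F_{\lambda,\rho}$ be the restriction of $W_\lambda v(t)$ to the set
$$\rho/2<r+\lambda^{-1}+d_{\Lambda_t}\le\rho .$$
By (2.5) and (2.6), $(\sum_\lambda\|F_{\lambda,\rho}\|_2^2)^{1/2}\lesssim e^{Ct}(r/\rho)^\gamma$.

If $\rho\le\frac12$, then by (2.1) the set $\{d_{\Lambda_t}\le\rho\}$ is covered by $O(e^{Ct}\rho^{-(n-1)/2})$ balls of radius $C\rho$. Partition it accordingly, and apply (2.7) and Cauchy–Schwarz:
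$$\Big\|\sum_\lambda W_\lambda^*F_{\lambda,\rho}\Big\|_1\lesssim e^{Ct}\rho^{1/2}(r/\rho)^\gamma .$$
Since $\gamma>\frac12$, the sum over $\rho\ge r$ is $O(e^{Ct}r^{1/2})$.

The rest of $v(t)$ consists of the terms with $\rho\ge1$ and the low frequency part $v-\sum W_\lambda^*W_\lambda v$. It has $L^2$ norm $O(e^{Ct}r^\gamma)$. This suffices, because $\cos(t\sqrt L)f$ is supported in a ball of radius $C(1+t)$. ∎

## 3. The upper bounds

We use two standard facts, both valid for measurable coefficients. First, finite propagation speed gives
$$\|\cos(t\sqrt L)f\|_1\lesssim(1+|t|)^{n/2}\|f\|_2\quad\text{if $f$ is supported in a unit ball.}\tag{3.1}$$

Second, the heat kernel satisfies Gaussian and Hölder estimates [SC]. By [KP, §3], it follows that for even $F\in C_c^\infty(\mathbb R)$, the kernel of $F(\sqrt L/\mu)$ with respect to $\varrho\,dy$ satisfies
$$|K_\mu(x,y)|+\frac{|K_\mu(x,y)-K_\mu(x,y')|}{(\mu|y-y'|)^\alpha}\lesssim\mu^n(1+\mu|x-y|)^{-N}\tag{3.2}$$
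for $0<\mu|y-y'|\le1$ and some $\alpha>0$. The bound is uniform for $F$ in bounded subsets of $C_c^\infty$. By scaling, it holds for all $\mu>0$.

Take a smooth partition $1=\psi_0(\tau)+\sum_\lambda\psi(\tau/\lambda)$ on $[0,\infty)$, with $\operatorname{supp}\psi\subset[\frac12,2]$. Let $\tilde\psi\in C_c^\infty(0,\infty)$ equal $1$ on $\operatorname{supp}\psi$. Put
$$T^z=(1+L)^{-z/2}e^{it\sqrt L},\qquad T^z_\lambda=T^z\psi(\sqrt L/\lambda).$$
Constants below are locally uniform in $t$ and polynomial in $\operatorname{Im}z$.

The low frequency part $T^z\psi_0(\sqrt L)$ equals $\psi_0(\sqrt L)+\sum_{k\ge0}2^{-k}F_k(2^k\sqrt L)$, with $F_k$ bounded in $C_c^\infty(0,\infty)$. By (3.2) it is bounded on every $L^p$, $1\le p\le\infty$.

For the other pieces, Fourier inversion of the evenly extended multiplier gives
$$T^z_\lambda=\int g_\lambda(t')\cos(t'\sqrt L)\,dt',\qquad|g_\lambda(t')|\lesssim\lambda^{1-\operatorname{Re}z}\big(1+\lambda\big||t'|-|t|\big|\big)^{-N}.\tag{3.3}$$

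**Proposition 3.1.** *Let $\kappa\in\{0,\frac12\}$. Suppose that $\|\cos(t\sqrt L)f\|_1\lesssim r^\kappa\|f\|_2$, locally uniformly in $t$, whenever $f$ is supported in a ball of radius $r\le1$. Then (1.1) holds for $s\ge(n-2\kappa)|1/p-1/2|$.*

*Proof.* Let $\operatorname{Re}z=s_1:=n/2-\kappa>0$. If $f$ is supported in a ball of radius $r\ge1/\lambda$, then
$$\|T_\lambda^zf\|_1\lesssim(\lambda\min(r,1))^{-s_1}r^{n/2}\|f\|_2.\tag{3.4}$$
For $r\le1$ this follows from (3.3), using the hypothesis for $|t'|\le|t|+1$ and (3.1) otherwise. For $r>1$, split $f$ into unit pieces.

Let $\varrho f$ be an $L^2$ atom of the real Hardy space, supported in $B(x_0,r)$. By (3.4), the terms with $\lambda r\ge1$ have total $L^1$ norm $O(1)$. For $\lambda r<1$, cancellation and (3.2) give
$$|\tilde\psi(\sqrt L/\lambda)f(x)|\lesssim(\lambda r)^\alpha\lambda^n(1+\lambda|x-x_0|)^{-N}.$$
Split this function into pieces of diameter $1/\lambda$ and apply (3.4). The result is $\|T^z_\lambda f\|_1\lesssim(\lambda r)^\alpha$, which is also summable.

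Thus $T^z\varrho^{-1}$ maps the Hardy space to $L^1$ when $\operatorname{Re}z=s_1$. It is bounded on $L^2$ when $\operatorname{Re}z\ge0$. Analytic interpolation [FS] and duality give the endpoint exponent. Larger $s$ follow because negative powers of $1+L$ are bounded on $L^p$. ∎

With $\kappa=\frac12$, Theorem 2 now gives **Theorem 1(a)**. With $\kappa=0$, (3.1) gives **the "if" part of Theorem 1(c)**.

**Proof of the Corollary.** By elliptic regularity and interpolation, $1+L:W^{s+2,p}\to W^{s,p}$ is an isomorphism for $0\le s\le1$. The operator $1+L$ has bounded imaginary powers on $L^p$ [DOS]. Complex interpolation and duality then give $\|(1+L)^{s/2}f\|_p\approx\|f\|_{W^{s,p}}$ for $|s|\le3$. Now apply (a). ∎

**Proof of Theorem 1(b).** Fix a small $\varepsilon>0$. For large $\lambda$, mollify $a$ and $\varrho$ at scale $\lambda^{-2}$, and call the resulting operator $L_\lambda$. The coefficients change by $O(\lambda^{-3/2})$ in $W^{1,\infty}$, so
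$$\|L-L_\lambda\|_{H^1\to H^{-1}}\lesssim\lambda^{-3/2}.$$
The new coefficients have second derivatives bounded by $R^2$, where $1\le R=o(\log\lambda)$.

After dilation by $R$, Theorem 2 applies to $L_\lambda$ with uniform constants, at time $Rt$. Note that $e^{CR|t|}\lesssim\lambda^\varepsilon$. Compare the two wave equations by Duhamel's formula and use finite propagation speed. For $f$ supported in a ball of radius $r=\lambda^{\varepsilon-1}$, we obtain
$$\|\cos(t\sqrt L)f\|_1\lesssim\lambda^\varepsilon r^{1/2}\|f\|_2+\lambda^{-3/2}\|f\|_{H^1}.$$

Let $K$ be the kernel of $\tilde\psi(\sqrt L/\lambda)$. By (3.2) and the spectral theorem, $\|K(\cdot,y)\|_2\lesssim\lambda^{n/2}$ and $\|K(\cdot,y)\|_{H^1}\lesssim\lambda^{n/2+1}$. Apply the last estimate to a smooth cutoff of $K(\cdot,y)$ to $B(y,r)$. The remaining tail contributes $O(1)$, by (3.1) and (3.2). Hence
$$\|\cos(t\sqrt L)\tilde\psi(\sqrt L/\lambda)\|_{1\to1}\lesssim\lambda^{(n-1)/2+2\varepsilon}.$$
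By (3.3), with (3.1) for large $|t'|$, we get $\|T^s_\lambda\|_{1\to1}\lesssim\lambda^{(n-1)/2+2\varepsilon-s}$. Interpolate with $\|T_\lambda^s\|_{2\to2}\lesssim\lambda^{-s}$, sum in $\lambda$, and use duality. ∎

## 4. The counterexample

Notation is local to this section. Put $d=n-1$ and fix $0<\eta<1/(100n)$. Choose an integer $M$ so large that $\ell=\log(200dM)$ satisfies $M\ge e^{(1-\eta)\ell}$. Put $\sigma=e^{-\ell}$. For a large integer $K$, define $T,\lambda,\epsilon$ by
$$T=(K+1)\ell,\qquad e^{dT}=\lambda^{1-6n\eta},\qquad\epsilon=\lambda^{-\eta}.$$
Constants may depend on $\eta$ and $M$, but not on $K$. Note that $T\approx\log\lambda$ and $e^{-T}\ll\epsilon$.

A *word* is a sequence $w=(\nu_1,\dots,\nu_K)$ with $\nu_j\in\{1,\dots,M\}^d$. The number $\mathcal N=M^{dK}$ of words satisfies
$$\lambda^{-\eta}e^{dT}\lesssim\mathcal N\le\lambda.\tag{4.1}$$

### 4.1 The metric

Use coordinates $(q,z)\in\mathbb R^d\times\mathbb R$, with $|q|$ small. For an $\mathbb R^d$-valued function $k$, put
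$$g[k]=\frac{(1+k\cdot q)^2dz^2+|dq|^2}{1-|q|^2}+\frac{(q\cdot dq)^2}{(1-|q|^2)^2}.$$

If $k$ depends only on $z$, this metric is hyperbolic. To see this, take a Lorentz orthonormal frame $e_0(z),\dots,e_n(z)$, with $e_0$ timelike, solving
$$e_0'=e_n,\qquad e_i'=k_ie_n\ \ (1\le i\le d),\qquad e_n'=e_0-\textstyle\sum_i k_ie_i .$$
Put $\Psi(q,z)=(1-|q|^2)^{-1/2}(e_0+\sum q_ie_i)$. Then $\partial_z\Psi=(1-|q|^2)^{-1/2}(1+k\cdot q)e_n$. So $\Psi$ is a local isometry from $g[k]$ to the hyperboloid $\mathbb H^n$. It maps each slice $z=\text{const}$ into a totally geodesic hyperplane.

Suppose that $q(z),v(z)$ solve
$$q'=(1+k\cdot q)v,\qquad v'=q+k+(k\cdot v)v.\tag{4.2}$$
Then $X=e_0+\sum q_ie_i$ and $Y=e_n+\sum v_ie_i$ satisfy $X'=(1+k\cdot q)Y$ and $Y'=X+(k\cdot v)Y$. Their span is constant, so $z\mapsto(q(z),z)$ traces a geodesic.

Choose $0\le b\in C_c^\infty(-\sigma,\sigma)$ with integral $1$. Choose $\Phi\in C_c^\infty(\{|q|<\frac12\})$ equal to $1$ for $|q|\le\frac14$. Define the prism arrays $k_*$, and for each word a function $k_w$, by
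$$k_*(q,z)=-2\epsilon\sum_{j=1}^Kb(z-j\ell)\sum_{\nu\in\{1,\dots,M\}^d}\nu\,\Phi(q/\epsilon-\nu),$$
$$k_w(z)=-2\epsilon\sum_{j=1}^Kb(z-j\ell)\,\nu_j .$$

**Lemma 4.1.** *For each word $w$, system (4.2) with $k=k_w$ has a solution on $[-1,T+1]$ such that $q_w(0)=q_w(T)=0$, $|q_w|+|v_w|\lesssim\epsilon$, and*
$$|q_w(z)-\epsilon\nu_j|\le\epsilon/8\quad\text{for }|z-j\ell|\le\sigma,\ 1\le j\le K.\tag{4.3}$$
*If $j$ is the last position at which $w$ and $w'$ differ, then*
$$|v_w(T)-v_{w'}(T)|\gtrsim\epsilon\,e^{-(T-j\ell)}.\tag{4.4}$$

*Proof.* Put $\Gamma=e^{-|\cdot|}*b$. Then $\Gamma''=\Gamma-2b$ and $0\le\Gamma(z)\le e^{\sigma-|z|}$. Also $|\Gamma-1|\le2\sigma$ on $[-\sigma,\sigma]$.

The function $\epsilon\sum_j\nu_j\Gamma(z-j\ell)$ solves $q''=q+k_w$. For $|z-j\ell|\le\sigma$, it is within $5\sigma dM\epsilon$ of $\epsilon\nu_j$. At $0$ and $T$, its size is at most $2\sigma dM\epsilon$. Subtract the solution of $q''=q$ with the same boundary values. By the maximum principle, the result satisfies (4.3) with $7\epsilon/200$ in place of $\epsilon/8$.

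The linear problem
$$q'=v+f_1,\qquad v'=q+f_2,\qquad q(0)=q(T)=0$$
has a solution operator bounded on $L^\infty$ uniformly in $T\ge1$, as one sees in the variables $q\pm v$. For $(q,v)=O(\epsilon)$, the nonlinear terms in (4.2) are $O(\epsilon^3)$ and have Lipschitz constant $O(\epsilon^2)$. The contraction principle gives an exact solution within $O(\epsilon^3)$ of the linear one. Extend it to $[-1,T+1]$ by $q''=q$.

For (4.4), note that both solutions obey the same equation on $[j\ell+\sigma,T]$. Its Lipschitz constant is $1+O(\epsilon^2)$. At the left endpoint the solutions are at least $\epsilon/2$ apart, by (4.3). Apply Gronwall's inequality backwards from $T$, using $T\epsilon^2\lesssim1$. ∎

Define
$$\mathcal T_w=\{-1\le z\le T+1,\ |q-q_w(z)|\le\epsilon/8\},\qquad Q=\{|q|\le\epsilon,\ |z-T|\le\epsilon\}.$$
All these sets lie in $\{|q|\le C_*\epsilon\}$ for some constant $C_*$.

Let $g_E$ be the Euclidean metric, and put
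$$G=g_E+\chi_0(q/\epsilon)\chi_1(z)\,(g[k_*]-g_E).$$
The cutoffs $\chi_0,\chi_1$ have uniformly bounded derivatives. Their product equals $1$ for $|q|\le C_*\epsilon$, $-1\le z\le T+1$. It is supported in the *block* $\{|q|\le2C_*\epsilon,\ -2\le z\le T+2\}$. From the formulas,
$$|\partial^\alpha(G-g_E)|\lesssim_\alpha\epsilon^{2-|\alpha|}.\tag{4.5}$$
By (4.3), **$G=g[k_w]$ on $\mathcal T_w\cup Q$ for every word $w$.**

Let $\Psi_w$ be the local isometry associated with $k_w$. Use the upper half-space model $\{(x,y):x\in\mathbb R^d,\ y>0\}$. Normalize so that $\Psi_w(0,0)=o:=(0,1)$ and the geodesic of Lemma 4.1 runs down the vertical axis.

This geodesic has speed $1+O(\epsilon^2)$ in the parameter $z$, and meets the slices at angle $\pi/2+O(\epsilon)$. Recall that $|x|/y$ is the hyperbolic sine of the distance to the axis. Hence on $\mathcal T_w$,
$$\log y=-z+O(\epsilon),\qquad|x|/y=(1+O(\epsilon))\,|q-q_w(z)|.\tag{4.6}$$
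Write $\rho$ for hyperbolic distance from $o$, and put $\rho_w=\rho\circ\Psi_w$.

### 4.2 A beam in hyperbolic space

For $\omega\in\mathbb R^d$, consider the Busemann function
$$B_\omega(x,y)=\log\frac{(1+|\omega|^2)\,y}{y^2+|x-\omega|^2}.$$
It satisfies $\Delta e^{\zeta B_\omega}=\zeta(\zeta-d)e^{\zeta B_\omega}$ and $|B_\omega|\le\rho$. Moreover, $B_\omega=\rho$ when $\omega$ is the endpoint $\omega_*$ of the ray from $o$ through $(x,y)$.

Choose $0\le A\in C_c^\infty((1,2)\times\{|\omega|<1\})$ with integral $1$. Put $\theta=\epsilon^2e^{-T}$ and
$$U(t,x,y)=\iint e^{(d/2+i\lambda\tau)B_\omega-it\sqrt{\lambda^2\tau^2+d^2/4}}\,A(\tau,\omega/\theta)\,\theta^{-d}\,d\omega\,d\tau .$$
This solves the wave equation on $\mathbb H^n$ exactly.

**Lemma 4.2.** *Let $0\le t\le T$, $e^{-T-2}\le y\le e^2$ and $|x|\le\epsilon y$.*

*(i) If $|t+\log y|\ge\frac14$ or $|x|\ge\epsilon y/20$, then $U$ and its first derivatives are $O(\lambda^{-\infty})$.*

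*(ii) With $H=e^{dT/2}\lambda^{-d/2+3d\eta}$,*
$$|U(T)|+\lambda^{-1}|U_t(T)|\lesssim H\,1_{\{|\rho-T|\le\lambda^{\eta-1}\}}+O(\lambda^{-\infty}).$$

*Proof.* (i) On the support of the integrand, $|\omega|\lesssim\epsilon^2y$ and $B_\omega=-\log y+O(\epsilon^2)$. The factor $\exp(-it(\sqrt{\lambda^2\tau^2+d^2/4}-\lambda\tau))$ has bounded $\tau$-derivatives. We may therefore take the phase to be $\lambda\tau(B_\omega-t)$. Integration by parts in $\tau$ handles the first case.

In the second case, use the variable $\omega/\theta$. The gradient of $B_\omega$ in this variable has size $\approx\theta\epsilon/y$. Derivatives of order $j\ge2$ are $O((\theta/y)^j)=O(\theta\epsilon/y)$. Since
$$\lambda\theta\epsilon/y\gtrsim\lambda\epsilon^3e^{-T}\ge\lambda^\eta,$$
repeated integration by parts applies. Differentiating $U$ costs only a fixed power of $\lambda$.

(ii) By (i) we may assume $y\approx e^{-T}$. Then $\omega_*=x(1+O(y^2))$. Use the variable $\omega/y$. On the ball $|\omega|/y\le2\epsilon$, the function $B_\omega$ has bounded derivatives and Hessian $-2I+o(1)$. This ball contains both the support of the amplitude and the maximum point $\omega_*$.

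Cut off smoothly at $|\omega-\omega_*|/y\approx\lambda^{\eta/4-1/2}$. On the outer part, each integration by parts gains $\lambda^{-\eta/2}$. The inner part is at most
$$Ce^{dT/2}(\lambda^{\eta/4-1/2}\epsilon^{-2})^d\lesssim H.$$
On the inner part, $|B_\omega-\rho|\lesssim\lambda^{\eta/2-1}$. So it is $O(\lambda^{-\infty})$ when $|\rho-T|>\lambda^{\eta-1}$, by integration by parts in $\tau$. The same proof applies to $\lambda^{-1}U_t$. ∎

### 4.3 The fronts are almost disjoint

Put
$$F_w=\{(q,z)\in Q:|\rho_w-T|\le\lambda^{\eta-1}\},\qquad m=\sum_w1_{F_w}.$$

**Lemma 4.3.** $\displaystyle\int_{\{m\ge2\}}m^2\lesssim\lambda^{4\eta-2}\,\mathcal N e^{dT}$.

*Proof.* Let $j$ be the last position at which $w$ and $w'$ differ. Put $f=\rho_w-\rho_{w'}$ and $\alpha=|df(0,T)|$.

At $(0,T)$ the metric is Euclidean, and $\nabla\rho_w$ is the unit vector in the direction $(v_w(T),1)$. By Lemma 4.1,
$$\alpha\gtrsim\epsilon e^{-(T-j\ell)}\ge e^{-2T},\qquad\partial_zf(0,T)=O(\epsilon\alpha).$$

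On $Q$ we have $\rho_w=T+O(\epsilon)$ and
$$\nabla^2\rho_w=\coth\rho_w\,(G-d\rho_w\otimes d\rho_w),$$
and likewise for $w'$. Subtracting gives $|\nabla^2f|\lesssim|df|+e^{-2T}$. Since $Q$ has diameter $O(\epsilon)$, Gronwall's inequality gives, throughout $Q$,
$$df=df(0,T)+O(\epsilon\alpha),\qquad d\rho_w=dz+O(\epsilon).$$

After an orthogonal change of $q$, the map $(f/\alpha,q_2,\dots,q_d,\rho_w)$ has differential $I+O(\epsilon)$ on the convex set $Q$. It is therefore injective, with Jacobian close to $1$. Consequently,
$$|F_w\cap F_{w'}|\lesssim\lambda^{2\eta-2}/\alpha\lesssim\lambda^{3\eta-2}e^{T-j\ell}.$$

For given $w$ and $j$ there are at most $M^{dj}\le e^{dj\ell}$ such words $w'$. Hence
$$\int m(m-1)\lesssim\lambda^{3\eta-2}K\mathcal Ne^{dT}.$$
Finally, $K\lesssim\lambda^\eta$, and $m^2\le2m(m-1)$ where $m\ge2$. ∎

### 4.4 The lower bound for one block

Let $\mathcal L$ be the nonnegative Laplace–Beltrami operator of any uniformly elliptic metric on $\mathbb R^n$ that equals $G$ on the block. Norms and inner products refer to its volume measure.

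Fix $0\le\varphi_*\in C_c^\infty(B(0,\frac18))$ with integral $1$, and put $\varphi=\lambda^n\varphi_*(\lambda\,\cdot)$. By (4.5),
$$\|\mathcal L^j\varphi\|_p\lesssim_j\lambda^{2j+n-n/p},\qquad j=0,1,\dots,\quad1\le p\le2.\tag{4.7}$$
Define
$$u_0=\lambda^{-2}\cos(T\sqrt{\mathcal L})\,\mathcal L\varphi,\qquad u_1=\lambda^{-1}\sin(T\sqrt{\mathcal L})\,\mathcal L^{1/2}\varphi .$$
Both have $L^2$ norm $O(\lambda^{n/2})$.

**Proposition 4.4.** *For large $K$, with constants independent of the metric outside the block,*
$$\int_Q(|u_0|+|u_1|)\gtrsim\lambda^{n/2-6n\eta}.$$

*Proof.* Choose a cutoff $\chi_w$ supported in $\mathcal T_w$, with $\partial^\alpha\chi_w=O(\epsilon^{-|\alpha|})$. Let it equal $1$ where $|q-q_w(z)|\le\epsilon/16$ and $-\frac12\le z\le T+\frac12$. Put
$$\mathcal U=\sum_w\chi_w\cdot(U\circ\Psi_w).$$
Each $U\circ\Psi_w$ solves the wave equation on $\mathcal T_w$. By (4.6) and Lemma 4.2(i), the terms containing derivatives of $\chi_w$ are negligible. Thus
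$$\|(\partial_t^2+\mathcal L)\mathcal U\|_2=O(\lambda^{-\infty}),\qquad0\le t\le T.$$
Solving backwards from time $T$ gives
$$\langle\lambda^{-2}\mathcal L\,\mathcal U(0),\varphi\rangle=\langle\mathcal U(T),u_0\rangle-\langle\lambda^{-1}\mathcal U_t(T),u_1\rangle+O(\lambda^{-\infty}).\tag{4.8}$$

On $\operatorname{supp}\varphi$ we have $\chi_w=1$ and $|B_\omega\circ\Psi_w|\le\rho_w\le1/(4\lambda)$. The formula for $U$ then shows that each word contributes at least $\frac12$ to $\operatorname{Re}\lambda^{-2}\mathcal L\,\mathcal U(0)$ there. So the left side of (4.8) has modulus $\gtrsim\mathcal N$.

On $\mathcal T_w$ we have $|\rho_w-|z||\le\epsilon/4$. Hence the points of $\mathcal T_w$ with $|\rho_w-T|\le\lambda^{\eta-1}$ lie in $F_w$. Lemma 4.2(ii) and (4.8) now give
$$\mathcal N\lesssim H\int_Qm\,(|u_0|+|u_1|).$$

By Cauchy–Schwarz, Lemma 4.3 and (4.1), the square of the contribution of $\{m\ge2\}$ is
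$$\lesssim H^2\lambda^{4\eta-2}\mathcal Ne^{dT}\lambda^n=\mathcal Ne^{dT}\lambda^{-2\eta}\lesssim\mathcal N^2\lambda^{-\eta}.$$
For large $K$ this contribution can be absorbed on the left. Therefore
$$\int_Q(|u_0|+|u_1|)\gtrsim\frac{\mathcal N}{H}\gtrsim e^{dT/2}\lambda^{d/2-(3d+1)\eta}\ge\lambda^{n/2-6n\eta}.\qquad∎$$

### 4.5 Proof of Theorem 1(c)

It remains to construct $g$ and prove the "only if" part.

**One rescaled block.** Suppose that the coefficient matrix of a metric $g$ equals $G(Tx)$ on the block shrunk by the factor $T$. Let $L=-\Delta_g$. Dilation by $T$ conjugates $L$ to $T^2\mathcal L$, with $\mathcal L$ as in §4.4.

Let $1<p\le2$ and $0\le s\le n$. Denote by $A_{p,s}\in[0,\infty]$ the $L^p$ operator norm of $(1+L)^{-s/2}e^{i\sqrt L}$. By complex conjugation, the norm is the same with $e^{-i\sqrt L}$.

The heat semigroup is contractive on $L^p$. We may therefore use the moment inequalities
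$$\|\mathcal L^{1/2}f\|_p\le C\|f\|_p^{1/2}\|\mathcal Lf\|_p^{1/2},$$
$$\|(1+T^2\mathcal L)^{s/2}f\|_p\le C_s\|f\|_p^{1-s/(2n)}\|(1+T^2\mathcal L)^nf\|_p^{s/(2n)},$$
whose constants do not depend on the metric. Together with (4.7), they give
$$\|u_0\|_p+\|u_1\|_p\lesssim C_s\,A_{p,s}\,(T\lambda)^s\lambda^{n-n/p}.$$
Since $|Q|\lesssim1$, Proposition 4.4 applies by Hölder's inequality. For all $K\ge K(\eta)$, we obtain
$$A_{p,s}\ge C_s^{-1}\lambda^{n/p-n/2-s-7n\eta}.\tag{4.9}$$
Here the extra power of $\lambda$ absorbs $T^n$ and all constants depending on $\eta$. The threshold $K(\eta)$ does not depend on $p$ or $s$.

**Its regularity.** By (4.5), the perturbation $G(Tx)-g_E$ has $C^1$ norm $O(T\epsilon)$. Its gradient has modulus of continuity $O(\min(T^2\tau,T\epsilon))$. Divide this modulus by the right side of (1.2).

- For $\tau\le\epsilon^{1/2}$ we have $\log(1/\tau)\gtrsim T$, so the ratio is $O(1/\Omega(\tau))$.
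- For $\epsilon^{1/2}\le\tau\le\frac12$, the ratio is $O(T\epsilon^{1/2})$.

For fixed $\eta$, the ratio therefore tends to $0$ uniformly in $\tau$ as $K\to\infty$.

**Gluing.** Take $\eta_i\to0$. Choose $K_i\ge K(\eta_i)$ so large that:

- $\lambda_i\ge i$;
- the $C^1$ norm and the ratio above are at most $2^{-i-1}$;
- the rescaled block has transverse radius at most $2^{-i-2}$.

Translate the $i$-th rescaled block by $(2^{-i},0,\dots,0)$. The translated blocks are disjoint and lie in a compact set. Adding all the perturbations to $g_E$ gives a metric $g$ satisfying (1.2).

For this metric, (4.9) holds with $(\eta,\lambda)=(\eta_i,\lambda_i)$ for every $i$. Letting $i\to\infty$ shows that $A_{p,s}=\infty$ whenever $s<n(1/p-1/2)$. The case $p>2$ follows by duality. ∎
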